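\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.25cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gapac}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\hooksymp}{\overset{s}\hookrightarrow}

\begin{document}

\title{Coiled disks and stabilized embeddings into ellipsoids}
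\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symplectic embeddings of $E(1,a)\times\C$ into $E(\mu,\mu b)\times\C$. For every real $b>2$ we construct new embeddings, by moving a disk along a track in which it overlaps itself many times. These do strictly better than symplectic folding for all $a>b+1$ outside of a discrete set. For every integer $b\geq 3$ we show that they are optimal on an explicit union of intervals of density one half. The matching obstructions come from higher symplectic capacities and from rational curves with a cusp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Context}

\subsubsection{Stabilized embeddings}
Let $E(a_1,a_2)\subset\C^2$ be the ellipsoid given by $\pi|z_1|^2/a_1+\pi|z_2|^2/a_2\leq 1$, and put $\mu E(a_1,a_2):=E(\mu a_1,\mu a_2)$. Multiplying an embedding problem by $\C^N$ removes the volume constraint, and Guth \cite{Guth} discovered that this allows an unbounded amount of squeezing. For $a,b\geq1$ and $N\geq 1$ put
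\[
c_b^N(a):=\inf\{\mu \;:\; E(1,a)\times\C^N\hooksymp \mu E(1,b)\times\C^N\},\qquad c_b:=c_b^1 .
\]
We have $c_b^N\leq c_b$. By scaling, $c_b^N(a)$ is nondecreasing in $a$ and $c_b^N(a)/a$ is nonincreasing, so these functions are continuous.

\begin{question}\label{q:main}
What is $c_b^N(a)$?
\end{question}

For the ball ($b=1$), after work of Hind--Kerman \cite{HK}, Hind \cite{Hind} and others, the question was settled by McDuff--Siegel \cite{MS3}. Their results on del Pezzo surfaces, combined with \cite{CGHS}, also cover $b=2$. In both cases the answer agrees with the four-dimensional one up to the accumulation point of an infinite staircase, and after that it is given by symplectic folding.

\subsubsection{Higher capacities}
Siegel \cite{HSC} used rational symplectic field theory to define capacities $\gapac_\bb$ and $\gapac_k$ which are unchanged by stabilization. He showed that the $\gapac_k$ are optimal for $b=1$ and $a\in3\Z_{\geq1}-1$, and he conjectured that the $\gapac_\bb$ always give the answer to Question~\ref{q:main} \cite[\S1.3]{HSC}. An unperturbed version $\widetilde{\gapac}_k$ of $\gapac_k$ was constructed in \cite{MS1}. Closely related obstructions come from rational curves with a cusp \cite{MS2,MS3}. These are conjectured in \cite{MS4} to be complete for closed four-dimensional targets, and it is explained there, in the example of $E(1,3)$, how they apply to ellipsoids.

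\subsubsection{Folding}
Any proof of completeness has to construct embeddings. For $b\geq2$ and $a\geq b+1$, Cristofaro-Gardiner--Hind--Siegel \cite{CGHS} used Hind's folding to show
\begin{equation}\label{eq:fold}
c_b^N(a)\leq\frac{2a}{a+b-1},
\end{equation}
and they showed that the higher capacities give equality when $a,b$ are integers of opposite parity. As far as we know, for $b\geq 3$ this discrete set accounts for all published values of $c_b^N(a)$ with $a$ large.

\subsection{Main results}

\subsubsection{New embeddings}
Given a real number $b>2$ and an integer $j>b$, put
\begin{equation}\label{eq:params}
\ell:=2j-b-2,\qquad a_j:=2j-b+1-\frac{b-2}{j-2}.
\end{equation}

\begin{thm}\label{thm:emb}
For every real $b>2$, every integer $j>b$, and all $N\geq1$, we have
\[
c_b^N(a)\leq
\begin{cases}
\dfrac{\ell a}{(j-2)a+j-b}&\text{for } 2\leq a\leq a_j,\\[3mm]
a/j&\text{for } a\geq a_j.
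\end{cases}
\]
\end{thm}

In contrast with the cases $b=1,2$, folding is therefore almost never optimal.

\begin{cor}\label{cor:fold}
If $b>2$, $a>b+1$, and $a+b$ is not an odd integer, then the inequality \eqref{eq:fold} is strict. In particular, for an integer $b\geq3$ and real $a\geq b+1$, equality holds in \eqref{eq:fold} exactly at the values of $a$ found in \cite{CGHS}.
\end{cor}

\subsubsection{Sharpness}
The second bound in Theorem~\ref{thm:emb} shows that the capacities $\widetilde{\gapac}_k$ are optimal on whole intervals.

\begin{thm}\label{thm:steps}
Let $b>2$ be real and $j>b$ an integer. For all $N\geq 1$ we have
\[
c_b^N(a)=a/j\qquad\text{for}\quad a_j\leq a\leq 2j-\lceil b\rceil+1,
\]
and the lower bound is given by $\widetilde{\gapac}_k$ with $k=2j-\lceil b\rceil+1$.
\end{thm}

\noindent This interval has positive length if $\frac{b-2}{j-2}>\lceil b\rceil-b$, which holds for all $j$ when $b$ is an integer. In that case the first bound is also optimal, on a much longer interval.

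\begin{thm}\label{thm:main}
Let $b\geq3$ and $j\geq b+2$ be integers. Put $\xi:=\frac12\big(\ell+\sqrt{\ell^2-4}\big)$ and $\alpha_j:=\ell+1+\frac{\ell}{\xi-1}$. Then $\alpha_j<a_j$, and we have
\[
c_b(a)=
\begin{cases}
\dfrac{\ell a}{(j-2)a+j-b}&\text{for } \alpha_j\leq a\leq a_j,\\[3mm]
a/j&\text{for } a_j\leq a\leq 2j-b+1.
\end{cases}
\]
The intervals $[\alpha_j,2j-b+1]$ are disjoint and their lengths tend to $1$, so their union has density $\frac12$ in $[1,\infty)$.
\end{thm}

\begin{example}
The first cases for the target $E(1,3)$ appear in Table~\ref{tab}. For instance, we have $c_3(\frac{23}{3})=\frac{23}{15}\approx1.533$. Folding needs $\mu\approx 1.586$ here, and a four-dimensional embedding needs $\mu\geq\sqrt{23}/3\approx1.599$ for volume reasons.
\end{example}

\begin{table}[h]
\[
\begin{array}{|c|c|c|c|c|c|}
\hline
j&\alpha_j&a_j&2j-2&c_3\text{ on }[\alpha_j,a_j]&c_3\text{ on }[a_j,2j-2]\\ \hline
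5&7.31\ldots&23/3&8&5a/(3a+2)&a/5\\ \hline
6&9.19\ldots&39/4&10&7a/(4a+3)&a/6\\ \hline
7&11.14\ldots&59/5&12&9a/(5a+4)&a/7\\ \hline
\end{array}
\]
\caption{Theorem~\ref{thm:main} for $b=3$.}\label{tab}
\end{table}

\begin{remark}[on Siegel's conjecture]
Our results fall short of the full conjecture. We do not determine $c_b$ on the gaps between the above intervals, and for nonintegral $b$ we determine it on at most finitely many intervals. On $[\alpha_j,a_j]$ the lower bound is proved only for $N=1$, because of a hypothesis in the result we quote from \cite{MS3}. That lower bound comes from somewhere injective rational curves with one cusp. These are the obstructions which the capacities $\gapac_\bb$ are expected to record \cite[\S6.3]{HSC}, but we neither prove nor use this. None of our arguments depends on virtual techniques in symplectic field theory.
\end{remark}

\subsubsection{The construction}
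We cut the domain into solid tori. To embed its stabilization, it suffices to embed these solid tori one at a time, in a continuous way. Each one is obtained by suspending a loop of \emph{immersed} disks in the first factor of the target. The disk slides along a narrow track which winds up to $j$ times around the origin. It overlaps itself, but overlapping sheets have different values of the generating Hamiltonian, so the suspension is embedded. Each turn adds a definite amount of action, whereas its cost in the second factor is only the width of the track.

Several ingredients are familiar. Separating sheets by a shear is the lifting step of symplectic folding \cite{LM,Sch}, whose use in a stabilizing factor goes back to \cite{Guth,HK,Hind}. The suspension is modeled on Lagrangian suspension \cite{Pol}, and slit disks and wrapping appear in \cite{Tra,Sch}. Paths of embedded tori with prescribed areas are studied in \cite{HZ}. For the obstructions we follow the strategy of \cite{MS3}, which obtains cuspidal curves from the tropical vertex.

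\subsection{Outline}
In \S\ref{sec:slices} we reduce stabilized embeddings to families of loops of immersed disks. In \S\ref{sec:coil} we construct the loops and prove Theorem~\ref{thm:emb}. In \S\ref{sec:curves} we construct the obstructing curves. The remaining results are deduced in \S\ref{sec:comp}.

\section{Embeddings from slices}\label{sec:slices}

In this section we explain how to assemble a stabilized embedding from embeddings of hypersurfaces, and how to produce the latter by suspension.

We write $z_k=\sqrt{x_k/\pi}\,e^{2\pi i\theta_k}$, so that $\omega=d\lambda$ with $\lambda=\sum x_k\,d\theta_k$. We use the same letters for the corresponding forms on $\C$. For $\Omega\subset\R^2_{\geq0}$ put $X_\Omega:=\{(x_1,x_2)\in\Omega\}\subset\C^2$, and view functions on $\Omega$ as functions on $X_\Omega$. Let $D(h)\subset\C$ be the closed disk of area $h$ centered at $0$, and let $R_\rho$ be rotation by the angle $2\pi\rho$. Throughout this section $U:=\Int \mu E(1,b)$.

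\subsection{Separating the sheets of an immersion}

\begin{lemma}\label{lem:shear}
Let $\Omega$ be compact and $F:\Omega\to\R$ continuous. Suppose that a symplectic immersion $\iota$ of a neighborhood of $X_\Omega$ into $U$ is injective on each level set of $F$. Then $\Int X_\Omega\times\C\hooksymp U\times\C$.
\end{lemma}

\begin{proof}
Since $\iota$ is locally injective, the set of pairs $z\neq z'$ in $X_\Omega$ with $\iota(z)=\iota(z')$ is compact, and on it we have $F(z)\neq F(z')$. After rescaling and approximating $F$, we get a smooth function $G(x_1,x_2)$ with $|G(z)-G(z')|>2$ for all such pairs.

Let $(s,t)$ be coordinates on $\R^2$. For a suitable choice of sign, the time one flow of the Hamiltonian $\pm tG(z)$ on $\C^2\times\R^2$ is
\[
(z,s,t)\mapsto(\varphi^t(z),\,s+G(z),\,t),
\]
where $\varphi^t$ is the flow of $\pm G$. The flow $\varphi^t$ preserves $x_1$ and $x_2$, and hence it preserves $X_\Omega$ and $G$. So we can define a symplectic immersion
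\[
\Int X_\Omega\times(-1,1)\times\R\to U\times\R^2,\qquad (z,s,t)\mapsto(\iota(\varphi^t(z)),\,s+G(z),\,t).
\]
If $(z,s,t)$ and $(z',s',t)$ have the same image, then $|G(z)-G(z')|=|s-s'|<2$. This forces $\varphi^t(z)=\varphi^t(z')$, and the two points coincide. Finally, the strip $(-1,1)\times\R$ is symplectomorphic to $\C$.
\end{proof}

\begin{definition}
A \emph{placement} of a compact set $Z\subset\C^2$ is a symplectic embedding $\iota$ of a neighborhood of $Z$ into $U$ such that $\iota^*\lambda-\lambda$ is exact. A family of placements $\iota_\sigma$ of sets $Z_\sigma$, $\sigma\in[0,1]$, is \emph{smooth} if $\{(\sigma,z):z\in Z_\sigma\}$ is compact and $\iota_\sigma(z)$ is defined and smooth on a neighborhood of this set.
\end{definition}

By exactness, a smooth family of placements of a fixed set $Z$ is induced near $Z$ by a compactly supported Hamiltonian isotopy of $U$.

\begin{prop}\label{prop:slices}
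Let $\Omega$ be compact and $F:\Omega\to\R$ continuous, with $\{F\leq0\}\subset U$. Let $\sigma\mapsto f(\sigma)$ be continuous and nondecreasing on $[0,1]$, with $f(0)=0$ and $f(1)\geq\max F$. Suppose that there is a smooth family of placements $\iota_\sigma$ of the sets $\{F=f(\sigma)\}$, with $\iota_0$ the inclusion. Then $\Int X_\Omega\times\C\hooksymp U\times\C$.
\end{prop}

\begin{proof}
By compactness there is a partition $0=\sigma_0<\dots<\sigma_k=1$ such that, for $\sigma\in[\sigma_{i-1},\sigma_i]$, the maps $\iota_\sigma$ are placements of $Z_i:=\{f(\sigma_{i-1})\leq F\leq f(\sigma_i)\}$. Hence there are symplectomorphisms $\Psi_i$ of $U$ with $\Psi_i\circ\iota_{\sigma_i}=\iota_{\sigma_{i-1}}$ near $Z_i$.

Define $\iota$ to be the inclusion near $Z_0:=\{F\leq0\}$ and $\Psi_1\circ\dots\circ\Psi_i\circ\iota_{\sigma_i}$ near $Z_i$. Consecutive definitions agree near $Z_{i-1}\cap Z_i$. A point of $Z_i\cap Z_{i'}$ lies in all intermediate pieces, so $\iota$ is a well-defined symplectic immersion near $X_\Omega$. Each level set of $F$ lies in a single $Z_i$, so Lemma~\ref{lem:shear} applies.
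\end{proof}

\subsection{Suspension}
Our level sets will be contained in the solid tori
\[
V(h,\rho,c):=\{x_1\leq h,\; x_2+\rho x_1=c\}\subset\C^2,\qquad \rho\geq 0,\quad c>\rho h.
\]

\begin{definition}\label{def:loop}
A \emph{$\rho$-loop} on $D(h)$ is a smooth family $(\gamma_t,H_t)_{t\in\R}$, where $\gamma_t$ is a symplectic immersion of a neighborhood of $D(h)$ into $\C$ and $H_t$ is a function on this neighborhood, such that
\[
dH_t=\omega(\dot\gamma_t,d\gamma_t(\cdot)),\qquad \gamma_{t+1}=\gamma_t\circ R_\rho,\qquad H_{t+1}=H_t\circ R_\rho.
\]
Its \emph{action} is $\int_0^1\big(\lambda(\dot\gamma_t(0))+H_t(0)\big)\,dt$. It is \emph{admissible} if for all $t$:
\begin{enumerate}
\item[(a)] the map $(\gamma_t,H_t):D(h)\to\C\times\R$ is injective;
\item[(b)] on $D(h)$ we have $H_t>0$ and $\pi|\gamma_t|^2+H_t/b<\mu$.
\end{enumerate}
The \emph{standard} $\rho$-loop of action $c$ is $\gamma_t=R_{\rho t}$, $H_t(y)=c-\rho\pi|y|^2$.
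\end{definition}

\begin{lemma}\label{lem:susp}
An admissible $\rho$-loop on $D(h)$ of action $c>\rho h$ determines a placement of $V(h,\rho,c)$. It depends smoothly on the data, and for the standard loop it is the inclusion.
\end{lemma}

\begin{proof}
For $y$ near $D(h)$ and $s$ near $0$ put
\[
e(y,t,s):=\Big(\gamma_t(y),\ \sqrt{(H_t(y)+s)/\pi}\;e^{2\pi i t}\Big).
\]
This descends to the quotient by $(y,t+1,s)\sim(R_\rho y,t,s)$. The first component pulls $\omega$ back to $\omega-dH_t\wedge dt$, and the second to $d(H_t+s)\wedge dt$. Hence $e^*\omega=\omega+ds\wedge dt$, and $e$ is a symplectic immersion.

On $\{s=0\}$ the argument of the second component determines $t$ modulo $1$, so $e$ is injective there by (a). It is therefore an embedding nearby, with image in $U$ by (b). The corresponding map $e_0$ for the standard loop of action $c$ parametrizes a neighborhood of $V(h,\rho,c)$, and we take $e\circ e_0^{-1}$. This is exact, since its domain retracts to the circle $\{y=0,\,s=0\}$, on which $e^*\lambda$ and $e_0^*\lambda$ both have integral $c$.
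\end{proof}

\section{Coiling a disk}\label{sec:coil}

Fix a real number $b>2$ and an integer $j>b$, and put
\[
\beta:=\frac{b-2}{j-2}\in(0,1),\qquad h_*:=\frac1{2-\beta}=\frac{j-2}{\ell}\in(\tfrac12,1).
\]
We have $a_j-j=(j-1)(1-\beta)>0$ and $(a_j-1)h_*=j-1$. Consider the union of triangles
\[
\Omega_j:=\{x_2+2x_1\leq1+h_*\}\cup\{x_2+a_jx_1\leq j\}\subset\R^2_{\geq0},
\]
whose hypotenuses cross at $(h_*,1-h_*)$. The goal of this section is the following.

\begin{prop}\label{prop:coil}
For all $0<\nu<1<\mu$ we have $\Int X_{\nu\Omega_j}\times\C\hooksymp\mu E(1,b)\times\C$.
\end{prop}

We fix $\nu$ and a sufficiently small $\eta>0$, and we take $\mu=1+\sqrt\eta$. The constants in $O(\eta)$ depend only on $b$ and $j$.

\subsection{The slices}\label{subsec:slices}
Choose $h_{\min}\in(0,h_*)$ with $j-(a_j-j)h_{\min}>\nu j$. Our parameters $(h,\rho,\kappa)$ run through three consecutive segments:
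\begin{enumerate}
\item[(A)] $h=h_*$, $\rho=2$, and $\kappa$ increases from $0$ to $1-h_*$;
\item[(B)] $h=h_*$, $\kappa=1-h_*$, and $\rho$ increases from $2$ to $j$;
\item[(C)] $\rho=j$, $\kappa=1-h$, and $h$ decreases from $h_*$ to $h_{\min}$.
\end{enumerate}
Put
\[
\eps:=1-h/h_*,\qquad c:=1+(\rho-1)(\eps+h).
\]
Note that $\eps=0$ on (A) and (B), and that $c-\rho h=1-h+(\rho-1)\eps>0$. We also have
\begin{equation}\label{eq:lanes}
0\leq\eps\leq\kappa\leq1-h\ \text{ always},\qquad \eps+h-\kappa=\beta h\ \text{ on (B) and (C)}.
\end{equation}

Consider the lines $L:=\{x_2+\rho x_1=c+\sqrt\eta\}$. Along (A) this is the fixed line $L_0=\{x_2+2x_1=1+h_*+\sqrt\eta\}$. Along (B) it is given by $x_2=1-h_*+\rho(h_*-x_1)+\sqrt\eta$. Along (C) it has fixed slope, and $c=j-(a_j-j)h$. Thus over $0\leq x_1<h_*$ the line moves strictly upward along (B) and (C).

If $x\in\nu\Omega_j$ lies on or above $L_0$, then $x/\nu$ is not in the first triangle of $\Omega_j$. Hence $x_1<\nu h_*$ and $x_2+a_jx_1\leq\nu j$. By the choice of $h_{\min}$, the point $x$ lies on exactly one of the lines of (B) and (C). Parametrize these lines by $[0,1]$ and let $F(x)$ be the parameter of the line through $x$. Below $L_0$ put $F(x):=x_2+2x_1-(1+h_*+\sqrt\eta)$. This defines a continuous function $F:\nu\Omega_j\to\R$.

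\begin{lemma}\label{lem:levels}
We have $\{F\leq0\}\subset U$. The level set of $F$ with parameters $(h,\rho,\kappa)$ is contained in $V(\nu h,\rho,c+\sqrt\eta)$.
\end{lemma}

\begin{proof}
If $F\leq 0$, then $x_1+x_2/b\leq\frac12(x_2+2x_1)<1$. For the second claim we need $x_1\leq\nu h$, which was shown above when $h=h_*$. On (C), subtracting $x_2+jx_1\geq j-(a_j-j)h$ from $x_2+a_jx_1\leq\nu j$ gives
\[
(a_j-j)x_1\leq(a_j-j)h-(1-\nu)j\leq\nu(a_j-j)h,
\]
where we used $(a_j-j)h\leq j$.
\end{proof}

\subsection{Slitting the disk}

\begin{lemma}\label{lem:slit}
There is a Hamiltonian isotopy $(\psi_s)_{s\in[0,1]}$ of $\C$, generated by a function which is supported in $\Int D(1)$ and bounded in absolute value by $\eta^2$, such that $\psi_1(D(\nu))$ is disjoint from the ray $\R_{\geq0}$.
\end{lemma}

\begin{proof}
Write points of $\C$ as $u+iv$. Choose a vector field $g(u)\partial_u$, compactly supported in $\R\cap\Int D(1)$, whose time one flow moves $0$ to the right of $D(\nu)$. This flow moves all of $\R_{\geq0}$ off $D(\nu)$. Up to sign, it is the restriction to $\R$ of the Hamiltonian flow of $g(u)\,v\,\chi_0(v)$, where $\chi_0$ is any cutoff function equal to $1$ near $0$. If $\chi_0$ has small enough support, then this function has the required support and size. Let $\psi_s$ be the inverse flow.
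\end{proof}

By compactness we can fix $\delta\in(0,\eta)$ such that the angle $\theta_1\in(0,1)$ satisfies $2\delta<\theta_1<1-2\delta$ on $\psi_1(D(\nu))$. Put $\psi^h_s(y):=\sqrt h\,\psi_s(y/\sqrt h)$. This isotopy preserves $D(h)$, and its Hamiltonian is also bounded by $\eta^2$. Writing $(x_1,\theta_1)$ for the coordinates of $\psi_1^h(y)$, define
\[
\chi:D(\nu h)\to\R\times(0,1),\qquad\chi(y)=(q,p):=(h\theta_1,\,1-x_1/h).
\]
This is a symplectic embedding for the form $dq\wedge dp$, and on its image we have $2\delta h<q<(1-2\delta)h$.

\subsection{The track}
The track consists of an inner lane of width $h$, one turn of an outer lane of width $h$, and then $\rho-2$ turns of a narrow lane which leads back to the inner one. For $\phi\in\R$, define its lower and upper edges by
\[
(l^0,r^0)(\phi):=
\begin{cases}
(\eps,\ \eps+h)&\text{if }\phi\leq1\text{ or }\phi>\rho,\\
(\kappa,\ \kappa+h)+\delta\kappa(\rho-\phi)\,(1,1)&\text{if }1<\phi\leq2,\\
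(\kappa,\ \eps+h)+\delta\kappa(\rho-\phi)\,(1,1)&\text{if }2<\phi\leq\rho.
\end{cases}
\]
Let $l,r$ be the convolutions of $l^0,r^0$ with a fixed smooth probability density supported in $[-\delta,\delta]$, and put $w:=r-l$. These depend smoothly on the parameters along each of (A), (B), (C). From \eqref{eq:lanes} we read off the following.
\begin{enumerate}
\item[(T1)] We have $w>0$. Outside of $(1-\delta,\rho+\delta)$ we have $(l,r)=(\eps,\eps+h)$, and outside of $(2-\delta,\rho+\delta)$ we have $w=h$. On (A) we have $w\equiv h$.
\item[(T2)] We have $0\leq l\leq\kappa+O(\eta)$ and $r\leq\kappa+h+O(\eta)$.
\item[(T3)] On (B) and (C), both $l$ and $r$ are nonincreasing on $[1+\delta,\infty)$ and strictly decreasing on $[1+\delta,\rho-\delta]$.
\item[(T4)] For $\phi\in[\delta,1-\delta]$ the following integrals are independent of $\phi$:
\begin{align*}
Q&:=\int_\phi^{\phi+\rho}w=\big(2+(\rho-2)\beta\big)h\leq bh,\\
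I&:=\int_\phi^{\phi+\rho}r=\kappa+h+(\rho-1)(\eps+h)+O(\eta).
\end{align*}
\end{enumerate}
Using the coordinate $q=\int_0^\phi w$ in place of $\phi$, define $\Gamma:\R\times(0,1)\to\C\setminus\{0\}$ by
\[
\Gamma(q,p):\qquad x_1=(1-p)\,r(\phi)+p\,l(\phi),\qquad\theta_1=\phi\ \operatorname{mod}1.
\]
We have $\Gamma^*\omega=-w\,dp\wedge d\phi=dq\wedge dp$, so $\Gamma$ is a symplectic immersion. It is far from injective, but it is injective on horizontal segments of the relevant length.

\begin{lemma}\label{lem:stream}
If $q<q'$ and $\Gamma(q,p)=\Gamma(q',p)$, then $q'-q\geq(1-2\delta)h$.
\end{lemma}

\begin{proof}
The corresponding angles $\phi<\phi'$ differ by a positive integer. On (A) this gives $q'-q\geq h$, so assume that we are on (B) or (C). If $1+\delta<\phi<\rho-\delta$, then by (T3) the value of $x_1$ at $\phi'$ is strictly smaller than at $\phi$, a contradiction. If $\phi\leq1+\delta$, then $w=h$ on $[\phi,\phi+1-2\delta]$. If $\phi\geq\rho-\delta$, then $w=h$ on $[\phi+2\delta,\phi+1]$. In either case $q'-q=\int_\phi^{\phi'}w\geq(1-2\delta)h$.
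\end{proof}

We slide the slit disk along the track by putting
\[
g_\tau:=\Gamma\circ\big(\chi+(\tau,0)\big):D(\nu h)\to\C,\qquad0\leq\tau\leq Q.
\]
This family is generated, in the sense of Definition~\ref{def:loop}, by the function $p=p\circ\chi$. By (T1), the map $g_0$ is $\psi_1^h$ followed by the translation $x_1\mapsto x_1+\eps$. By (T1) and (T4) we have $g_Q=R_\rho\circ g_0$. In particular $g_0$ and $g_Q$ are embeddings.

\subsection{The loops}\label{subsec:loops}
Fix a smooth nondecreasing function $A:[0,1-2\eta]\to[0,1]$ which is equal to $0$ and $1$ near the respective endpoints, satisfies $A'\leq1/(1-3\eta)$, and has $A'>0$ wherever $0<A<1$. For a constant $K$ to be chosen, put
\begin{equation}\label{eq:slide}
\gamma_t:=g_{QA(t)},\qquad H_t:=K+QA'(t)\,p\qquad\text{for }0\leq t\leq1-2\eta.
\end{equation}

In the remaining time we must go from $R_\rho\circ g_0$ to $g_0\circ R_\rho$. We use an extra parameter $d\in[0,1]$, in the following two situations.
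\begin{itemize}
\item If $\rho\in\Z$ and $d=0$, then $\gamma_t$ is constant and $H_t=K$.
\item If $\eps=0$, and either $\rho\in\Z$ or $d=1$, then we first follow $R_\rho\circ\psi_s^h$ as $s$ decreases from $1$ to $1-d$. We then follow $\psi_s^h\circ R_\rho$ as $s$ returns to $1$.
\end{itemize}
In the second situation each half takes time $\eta$. We take $1-s$ to be $d$ times a fixed function of $t$ which is symmetric about $t=1-\eta$, is constant near the three junctions, and has derivative at most $2/\eta$ in absolute value. We let $H_t$ be $K$ plus the generating Hamiltonian given by Lemma~\ref{lem:slit}, so that $|H_t-K|\leq2\eta$. The two recipes agree when both apply. Extending to all $t\in\R$, we obtain a $\rho$-loop on $D(\nu h)$.

We now compute its action. The two halves of the closing path contribute opposite amounts, apart from the constant $K$, because $R_\rho$ fixes $0$ and preserves $\lambda$. During \eqref{eq:slide}, the image of $0$ has constant $p$ and its angle runs over an interval $[\phi,\phi+\rho]$ as in (T4). So the action is
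\[
K+\int_\phi^{\phi+\rho}(r-pw)+Qp=K+I.
\]
We choose $K$ so that the action is $c+\sqrt\eta$. By (T4), this means
\begin{equation}\label{eq:K}
K=1-h-\kappa+\sqrt\eta+O(\eta).
\end{equation}

\begin{lemma}\label{lem:adm}
For $\eta$ sufficiently small, all of these loops are admissible.
\end{lemma}

\begin{proof}
For (a), note that $\gamma_t$ is an embedding during the closing path and whenever $A'(t)=0$. If $A'(t)>0$, then two points with the same value of $H_t$ have the same coordinate $p$. Their coordinates $q$ differ by less than $(1-2\delta)h$. If they also have the same image under $\gamma_t$, then they coincide by Lemma~\ref{lem:stream}.

For (b), we have $H_t\geq K-2\eta>0$ by \eqref{eq:lanes} and \eqref{eq:K}. During \eqref{eq:slide}, properties (T2) and (T4) give
\[
\pi|\gamma_t|^2+\frac{H_t}b=(1-p)\,r+p\Big(l+\frac{QA'}b\Big)+\frac Kb\leq\kappa+h+\frac Kb+O(\eta).
\]
The same upper bound holds during the closing path, where $\pi|\gamma_t|^2\leq\eps+h\leq\kappa+h$. Since $\kappa+h\leq1$ and $b>2$, equation \eqref{eq:K} shows that this bound is at most $1+\frac12\sqrt\eta+O(\eta)<\mu$.
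\end{proof}

\subsection{Completing the construction}

\begin{proof}[Proof of Proposition~\ref{prop:coil}]
We concatenate the following families of admissible loops:
\begin{enumerate}
\item run through (A) with $d=0$;
\item increase $d$ from $0$ to $1$, with $\rho=2$;
\item run through (B) with $d=1$;
\item decrease $d$ from $1$ to $0$, with $\rho=j$;
\item run through (C) with $d=0$.
\end{enumerate}
It remains to join the first of these loops to the standard one. It has $h=h_*$, $\rho=2$ and $\kappa=\eps=0$, so $(l,r)\equiv(0,h)$. It therefore has the form
\[
\gamma_t=R_{B(t)}\circ\psi_s^h,\qquad H_t=K+B'(t)\big(h-\pi|\gamma_t|^2\big),\qquad K=1-h+\sqrt\eta,
\]
where $s=1$, $B(t+1)=B(t)+2$, and $0\leq B'\leq2/(1-3\eta)\leq b$. For any $s\in[0,1]$ and any such function $B$, this formula defines a $2$-loop of embeddings with action $K+2h=c+\sqrt\eta$. It is admissible, since $H_t\geq K$ and $\pi|\gamma_t|^2+H_t/b\leq h+K/b<\mu$. Deforming $s$ to $0$, and $B(t)$ linearly to $2t$, we arrive at the standard loop.

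After reparametrizing near the junctions, Lemmas~\ref{lem:susp} and \ref{lem:levels} give a smooth family of placements of the level sets of $F$. It starts with the inclusion of $\{F=0\}$ and passes monotonically through all higher levels. Now apply Proposition~\ref{prop:slices}, and let $\eta$ be as small as needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Suppose that $2\leq a\leq a_j$. The triangle $\{x_2+ax_1\leq1+(a-1)h_*\}$ has its hypotenuse through $(h_*,1-h_*)$, so it is contained in $\Omega_j$. It is the moment image of $\frac{1+(a-1)h_*}{a}E(1,a)$. Proposition~\ref{prop:coil} therefore gives
\[
c_b(a)\leq\frac a{1+(a-1)h_*}=\frac{\ell a}{(j-2)a+j-b}.
\]
For $a\geq a_j$ we use instead $\frac jaE(1,a)\subset X_{\Omega_j}$. Finally, we have $c_b^N\leq c_b$.
\end{proof}

\section{Rational curves with a cusp}\label{sec:curves}

In this section we produce the obstructions which match the first bound in Theorem~\ref{thm:emb}. We use the following result of McDuff--Siegel. It combines \cite[Cor.~2.0.2]{MS3} with the deformation invariance proved in \cite{MS2}, and it is recorded in \cite[(1.2.1) and Prop.~2.2.6]{MS4}. A $(p,q)$ cusp is a curve singularity which is topologically equivalent to $\{x^p+y^q=0\}$.

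\begin{thm}\label{thm:MS}
Let $p\geq q\geq1$ be coprime. Let $C$ be a rational algebraic curve with a $(p,q)$ cusp in a smooth projective surface $M$, and assume $c_1([C])=p+q$. Let $\omega$ be a symplectic form on $M$ which is deformation equivalent to a K\"ahler form. If $\frac1\mu E(1,p/q)\times\C\hooksymp(M,\omega)\times\C$, then $\mu\geq p/\omega([C])$.
\end{thm}

\subsection{Pairs of polynomials}
We first recall what we need from the tropical vertex. Let $\ell\geq3$, and let $m,n\geq1$ be coprime. Compactify $\C^2$ to the toric surface with rays $(1,0)$, $(0,1)$, $(-m,-n)$, and remove its three fixed points. Let $D_1,D_2$ be the coordinate axes and $D_\infty$ the remaining boundary curve. Blow up $\ell$ general points on each of $D_1,D_2$, and call the result $W$.

The invariants of Gross--Pandharipande--Siebert \cite{GPS} count genus zero stable maps to $W$ which have intersection number $1$ with $D_\infty$ and $0$ with the proper transforms of $D_1,D_2$. By their work and that of Reineke \cite{Rei} (see \cite[Thms.~1 and 2]{GP}), the sum of these invariants over all such classes is $\ell$ times the Euler characteristic of the moduli space of stable representations of the $\ell$-Kronecker quiver of dimension $(m,n)$. This moduli space is smooth and projective with no odd cohomology \cite{KW}, and it is nonempty if $m^2+n^2<\ell mn$ (see \cite[\S4]{GP}). Under this inequality, such a stable map therefore exists.

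\begin{lemma}\label{lem:poly}
If $m,n$ are coprime and $m^2+n^2<\ell mn$, then there are $f,g\in\C[t]$ of degrees $m,n$ such that $f$ divides $g^\ell+1$ and $g$ divides $f^\ell+1$.
\end{lemma}

\begin{proof}
Consider a stable map as above. The three boundary curves of $W$ are noncompact, so no nonconstant component lies in them. Hence no component meets the proper transforms of $D_1,D_2$, and in particular none covers an exceptional curve. Since $\C^2$ contains no compact curves, there is exactly one nonconstant component, and it meets $D_\infty$ once and transversely. It is thus given by polynomials $(f,g)$ of degrees $(m,n)$. Let $(u_i,0)$ and $(0,v_i)$ be the blown up points. Disjointness from the proper transforms says that
\begin{equation}\label{eq:div}
f\ \Big|\ \prod_{i=1}^\ell(g-v_i),\qquad g\ \Big|\ \prod_{i=1}^\ell(f-u_i).
\end{equation}

We now specialize the $u_i$ and the $v_i$ to the $\ell$th roots of $-1$. The set of $(u,v)$ for which \eqref{eq:div} has a solution of degrees $(m,n)$ is constructible and dense. So there is a solution over the field of Puiseux series in which the $u_i$ and $v_i$ reduce to these roots. For the nonarchimedean absolute value, we then have $|g|=1$ at the roots of $f$ and $|f|=1$ at the roots of $g$. After an affine change of $t$, all roots of $fg$ have absolute value at most $1$, and they lie in at least two residue classes.

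Let $f_0,g_0$ be the leading coefficients. Suppose that a residue class contains $m'$ roots of $f$ and $n'$ roots of $g$, with multiplicity. Let $\Delta$ be the product of the distances between these roots of $f$ and these roots of $g$. Multiplying the values of $|f|$ at the $n'$ roots gives $|f_0|^{n'}\Delta=1$, and similarly $|g_0|^{m'}\Delta=1$. Thus $n'\log|f_0|=m'\log|g_0|$ for every class. Unless $|f_0|=|g_0|=1$, all of the vectors $(m',n')$ are then proportional to their sum $(m,n)$, which is impossible since $(m,n)$ is primitive. So $f$ and $g$ are integral with unit leading coefficients, and reducing \eqref{eq:div} proves the lemma.
\end{proof}

\subsection{Curves in a ruled surface}
Let $M$ be the $\CP^1$-bundle over $\CP^1$ obtained by gluing $\C_x\times\CP^1_y$ to $\C_{1/x}\times\CP^1_{Y}$ via
\[
Y=\frac{x^{\ell+2}}y-x^{\ell+1}+x.
\]
Let $\Phi$ be the class of a fiber. The section $S:=\{y=0\}=\{Y=\infty\}$ has self-intersection $\ell+2$, because $1/Y=x^{-\ell-2}y+O(y^2)$.

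\begin{prop}\label{prop:curve}
Let $m>n$ be as in Lemma~\ref{lem:poly}. Put $p:=(\ell+1)m-n$ and $q:=m-n$, and assume that $p,q$ are coprime. Then $M$ contains a rational curve $C$ with a $(p,q)$ cusp such that $[C]=m[S]-(m+n)\Phi$ and $c_1([C])=p+q$.
\end{prop}

\begin{proof}
With $f,g$ as in Lemma~\ref{lem:poly}, define a map $\CP^1\to M$ by
\[
x=\frac gf,\qquad\frac1y=f\cdot\frac{f^\ell+1}g.
\]
Then $1/y$ is a polynomial of degree $p$. Since $1/y=(f^\ell+1)/x$, we find that
\[
Y=x^{\ell+1}f^\ell+x=g\cdot\frac{g^\ell+1}f
\]
is also a polynomial. Hence the map meets $S$ only at $t=\infty$, where $x$ and $y$ vanish to orders $q$ and $p$. As these are coprime, the map is birational onto its image $C$, which has a $(p,q)$ cusp at this point.

The polynomials $f,g$ are coprime, so $[C]\cdot\Phi=m$. We also have $[C]\cdot[S]=p$, and these two numbers determine $[C]$ as stated. Finally, $c_1([S])=\ell+4$ and $c_1(\Phi)=2$ give $c_1([C])=(\ell+2)m-2n=p+q$.
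\end{proof}

\begin{cor}\label{cor:lower}
In the notation of Theorem~\ref{thm:main}, for all $a\geq\alpha_j$ we have
\[
c_b(a)\geq\frac{\ell a}{(j-2)a+j-b}.
\]
\end{cor}

\begin{proof}
For $s>0$, consider the toric Hirzebruch surface $M_s$ with moment polygon
\[
\{0\leq x_1\leq1+s,\quad x_2\geq0,\quad x_2+bx_1\leq b(1+s)+s\}.
\]
It contains $E(1,b)$. Its fiber $\Phi$ has area $1+s$, and its section $S_-$ of self-intersection $-b$ has area $s$. Since $\ell\equiv b$ modulo $2$, the ruled surfaces $M$ and $M_s$ are deformation equivalent. This identifies the fiber classes, and it identifies $[S]$ with $[S_-]+j\Phi$, the unique section class of square $\ell+2=2j-b$.

As $s\to0$, the area of the class in Proposition~\ref{prop:curve} therefore tends to
\[
mj-(m+n)=\frac{(j-2)p+(j-b)q}\ell .
\]
Theorem~\ref{thm:MS} now gives the desired inequality at $a=p/q$.

We have $p/q=\ell+1+\ell n/q$, and the condition $m^2+n^2<\ell mn$ is equivalent to $n/q>1/(\xi-1)$. Both coprimality conditions hold if $q$ is a prime not dividing $\ell n$. The resulting values of $p/q$ are dense in $[\alpha_j,\infty)$, and $c_b$ is continuous.
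\end{proof}

\section{Computations}\label{sec:comp}

It remains to compare the upper and lower bounds.

\begin{proof}[Proof of Theorem~\ref{thm:steps}]
By \cite[\S\S1.2--1.3]{MS1}, the capacities $\widetilde{\gapac}_k$ scale like area, are monotone under symplectic embeddings, and satisfy $\widetilde{\gapac}_k(E\times\C^N)=\widetilde{\gapac}_k(E)$ for four-dimensional ellipsoids $E$. Moreover, for $x>3/2$ and integers $i\geq 0$ we have
\[
\widetilde{\gapac}_k(E(1,x))=k\ \text{ if }k\leq x,\qquad\widetilde{\gapac}_{\lceil x\rceil+2i+1}(E(1,x))=\lceil x\rceil+i .
\]
Take $k=2j-\lceil b\rceil+1$, so that $\widetilde{\gapac}_k(E(1,b))=j$. For $a\leq k$ we have $\frac akE(1,k)\subset E(1,a)$, and hence $\widetilde{\gapac}_k(E(1,a))\geq a$. This gives $c_b^N(a)\geq a/j$. The opposite inequality for $a\geq a_j$ is Theorem~\ref{thm:emb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
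Since $j\geq b+2$ we have $\ell\geq j$, so $\xi-1>\ell-2\geq j-2$. As $a_j=\ell+1+\frac\ell{j-2}$, this gives $\alpha_j<a_j$. The formula on $[\alpha_j,a_j]$ follows from Theorem~\ref{thm:emb} and Corollary~\ref{cor:lower}. The formula on $[a_j,2j-b+1]$ is Theorem~\ref{thm:steps}. Finally, from $\ell-1<\xi<\ell$ we get
\[
2j-b<\alpha_j<2j-b+\frac2{\ell-2},
\]
which proves the last claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fold}]
Let $j$ be the integer with $2j-b-1<a<2j-b+1$. Then $j>\frac12(a+b-1)>b$, so $a/j<\frac{2a}{a+b-1}$. Using $2h_*-1=(b-2)/\ell$ and $a-1>\ell$, we also have
\[
1+(a-1)h_*=\frac{a+1}2+\frac{(a-1)(b-2)}{2\ell}>\frac{a+b-1}2.
\]
Thus both bounds in Theorem~\ref{thm:emb} are strictly smaller than \eqref{eq:fold}. For integral $b$, the remaining values of $a\geq b+1$ are the integers of the opposite parity, where equality holds by \cite[Thm.~1.1]{CGHS}.
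\end{proof}

\end{document}
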